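\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\def\N{\mathbf N}\def\Z{\mathbf Z}\def\Q{\mathbf Q}\def\R{\mathbf R}\def\T{\mathbf T}
\def\eps{\varepsilon}

\title{Simultaneous density of two $\times p,\times q$ orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Two distinct pairs $(p_1,q_1)$, $(p_2,q_2)$ of coprime integers $\ge2$ define an action of $\N^2$ on the two-dimensional torus. We show that every proper closed invariant set lies in finitely many rational horizontal and vertical circles. In particular, the points $(p_1^aq_1^bx,\,p_2^aq_2^by)$ are dense modulo $1$ for all irrational $x$ and $y$. The analogous statement in dimension three is false.
\end{abstract}

\section{Statements}

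Let $p_1,q_1,p_2,q_2$ be integers $\ge 2$ satisfying
\begin{equation}\label{hyp}
\gcd(p_1,q_1)=\gcd(p_2,q_2)=1,\qquad (p_1,q_1)\ne(p_2,q_2).
\end{equation}
Write $\N=\{0,1,2,\dots\}$ and $\T=\R/\Z$, and let $\|t\|$ be the distance from $t\in\T$ to $0$. We consider the two commuting endomorphisms of $\T^2$ given by
$$
A(x,y)=(p_1x,\,p_2y),\qquad B(x,y)=(q_1x,\,q_2y).
$$
A subset $Y$ of $\T^2$ is called \emph{invariant} if $AY\subset Y$ and $BY\subset Y$.

\begin{theorem}\label{main}
Let $Y\ne\T^2$ be a closed invariant set. There is an integer $M\ge1$ such that every $(x,y)\in Y$ satisfies $Mx=0$ or $My=0$.
\end{theorem}

Taking for $Y$ the set of points whose orbit avoids a given open set, we obtain the following consequence.

\begin{corollary}\label{dense}
For all irrational numbers $x$ and $y$, the set
$$
\bigl\{(p_1^aq_1^bx,\;p_2^aq_2^by)\ \mid\ a,b\in\N\bigr\}
$$
is dense in $\T^2$. More precisely, for each nonempty open set $U\subset\T^2$ there is an integer $M\ge1$ such that this set meets $U$ whenever neither $Mx$ nor $My$ is an integer.
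\end{corollary}

No Diophantine condition is imposed on $x$ or $y$, and they may be equal. The corollary applies for instance to $(2^a3^bx,\,3^a2^by)$, to $(2^a3^bx,\,2^a5^by)$, and to $(sx,\,s^2y)$ with $s=2^a3^b$.

The density of each coordinate separately is Furstenberg's theorem \cite{F}. Kra \cite{K} proved, for distinct pairs with $p_i<q_i$, that the \emph{sums} $\sum_ip_i^aq_i^bx_i$ are dense in $\T$. Meiri and Peres \cite{MP} proved that closed sets invariant under two diagonal endomorphisms with coprime corresponding eigenvalues have integer Hausdorff dimension, and they raised the problem of their structure \cite[Question 5.2]{MP}. As reformulated by Maucourant \cite{M}, the question is whether a proper closed invariant set must lie in a finite union of rational affine subtori. Maucourant gave a negative answer for two scalar endomorphisms of $\T^4$. Lindenstrauss and Wang \cite{LW} treated the product of a Cartan action with itself: all orbit closures are homogeneous in rank at least three, but not in rank two. Theorem \ref{main} answers the question affirmatively in $\T^2$ as soon as $A$ and $B$ are not both scalar. It is a topological counterpart of the measure-theoretic disjointness theorem of \cite{EL}.

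Our proof does not give an effective value of $M$. It uses coprimality, and does not cover pairs $(p_i,q_i)$ which are only multiplicatively independent.

\medskip\noindent{\bf Example.}
A variant of the construction in \cite{M} shows that the result does not extend to three coordinates. Let $(p_i,q_i)$, $i=1,2,3$, be pairs of integers in $[2,P]$. For $j\ge1$ and $i\equiv j \pmod 3$, put $m_j=p_i^{\,j!}$ if $j$ is even and $m_j=q_i^{\,j!}$ if $j$ is odd. Choose $r_j\in m_j^{-1}\Z$ with $0<r_{j+3}-r_j\le 1/m_{j+3}$, and let $x_i$ be the limit of $r_j$ along $j\equiv i \pmod 3$. Then
$$
0<x_i-r_j\le 2\cdot 2^{-(j+3)!}\qquad (j\equiv i \bmod 3).
$$
The numbers $1,x_1,x_2,x_3$ are linearly independent over $\Q$. Indeed $r_j,r_{j+1},r_{j+2}$ have a common denominator at most $P^{3(j+2)!}$, so a linear relation would also hold for these approximations for all large $j$. Comparing two consecutive values of $j$ shows that it is trivial.

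Suppose now that $(j+1)!\le\max\{a,b\}<(j+2)!$. Take $j'\in\{j,j+1\}$ even if $a\ge b$ and odd otherwise, and take $i\equiv j' \pmod 3$. Then $m_{j'}$ divides $p_i^aq_i^b$, whence
$$
\|p_i^aq_i^bx_i\|\le 2P^{2(j+2)!}\,2^{-(j+3)!}.
$$
This bound tends to $0$. Every accumulation point of the orbit of $(x_1,x_2,x_3)$ therefore has a zero coordinate.

\section{Elementary estimates}

Put $P=\max\{p_1,q_1,p_2,q_2\}$ and $\eps=1/(4P^2)$. The positive constants $\kappa_1,\dots,\kappa_4$ depend only on $P$.

In this section $(p,q)$ is one of the two pairs, and $\Omega$ is $\Z^2$ or $\N^2$. The elements $(a,b)$ of $\Omega$ are called \emph{sites}, and $a$ is the horizontal coordinate. As in Rudolph's work \cite{R}, we view an orbit as a two-dimensional picture. An \emph{array} is a map $u:\Omega\to\T$ with
$$
u(a+1,b)=p\,u(a,b),\qquad u(a,b+1)=q\,u(a,b).
$$
A site is \emph{small} for $u$ if $\|u(a,b)\|\le\eps$. For $\delta\in\R$, set
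$$
Q_\delta=\{(a,b)\in\Omega\mid u(a,b)\equiv\delta p^aq^b \bmod 1\},\qquad
\Delta_\delta=\{(a,b)\in Q_\delta\mid |\delta|p^aq^b\le\eps\}.
$$
The nonempty sets $\Delta_\delta$ are the \emph{triangles} of $u$. They may be infinite.

\begin{lemma}\label{triangles}
(a) A nonempty set $Q_\delta$ is a quadrant $\{a\ge a_0,\ b\ge b_0\}$, where $a_0$ and $b_0$ may be $-\infty$ if $\Omega=\Z^2$.

(b) The triangles form a partition of the set of small sites. Two small sites which are horizontally or vertically adjacent belong to the same triangle.
\end{lemma}

\begin{proof}
Clearly $Q_\delta+\N^2\subset Q_\delta$. If $(a,b')$ and $(a',b)$ lie in $Q_\delta$, with $a\le a'$ and $b\le b'$, then $u(a,b)-\delta p^aq^b\in\T$ is killed by the coprime integers $q^{b'-b}$ and $p^{a'-a}$, so it is $0$. Thus $Q_\delta$ is stable under coordinatewise minimum, and (a) follows.

At a small site, $u$ has a unique representative in $[-\eps,\eps]$, and this determines $\delta$. Since $(P+1)\eps<1$, the representatives at two adjacent small sites differ by the factor $p$ or $q$, so they give the same $\delta$.
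\end{proof}

We call $(a_0,b_0)$ the \emph{corner} of $\Delta_\delta$. We shall often use the following remark: if a triangle contains a site, it contains every site of its quadrant at which $p^aq^b$ is not larger.

If $a_0-1$ is a column of $\Omega$, the sites of $\Delta_\delta$ in the column $a_0$ form its \emph{left side}. The \emph{bottom side} is defined in the same way. For $(a_0,b)$ on the left side, $u(a_0-1,b)-\delta p^{a_0-1}q^b$ is a nonzero element of $\T$ killed by $p$. Hence
\begin{equation}\label{outside}
\|u(a_0-1,b)\|\ge \frac1{2P}>\eps .
\end{equation}
The next lemma describes the array further to the left.

\begin{lemma}\label{cycle}
Let $\Omega=\Z^2$, let $\{a_0\}\times I$ be a segment of the left side of a triangle of $u$, and let $w\ge1$. There are elements $\rho_w(b)\in p^{-w}\Z/\Z$, for $b\in I$, such that
$$
\|u(a_0-w,b)-\rho_w(b)\|\le\eps p^{-w},\qquad \rho_w(b+1)=q\,\rho_w(b).
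$$
They lie on a cycle of multiplication by $q$ which has at most $p^w$ elements and is invariant under translation by a subgroup of $\T$ of order at least $2^w/\kappa_1$.
\end{lemma}

\begin{proof}
Take $\rho_w(b)=u(a_0-w,b)-\delta p^{a_0-w}q^b$. This element is killed by $p^w$ but not by $p^{w-1}$, so its order $m$ is at least $2^w$.

The closure of the group generated by $q$ in $\prod_{\ell\mid p}\Z_\ell^\times$ is open. Indeed a suitable power of $q$ generates topologically an infinite, hence open, pro-$\ell$ subgroup of each factor, and the primes $\ell$ are distinct. So there is an integer $k\ge1$, depending only on $p$ and $q$, such that the cycle contains, with each of its points $t$, all of $t+k\Z t$. The group $k\Z t$ does not depend on $t$ and has order at least $m/k$.
\end{proof}

For an integer $h\ge1$ and for $m\ge0$, let $E_p(h,m)$ be the set of $t\in\T$ such that $\|p^jt\|>\eps$ for at most $m$ of the integers $j\in[0,h)$. Put
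$$
N(h,m)=P^{m+1}\sum_{0\le i\le m}\binom hi .
$$

\begin{lemma}\label{digits}
The set $E_p(h,m)$ is covered by at most $N(h,m)$ intervals of length $p^{-h}$.
\end{lemma}

\begin{proof}
If $\|p^jt\|\le\eps$, the digits of $t$ in base $p$ in positions $j+1$ and $j+2$ are equal. Hence the first $h$ digits of $t$ change value at most $m$ times.
\end{proof}

Note that $N(h,m)\le (P(h+1))^{m+1}$, and that $N(h,m)=e^{o(h)}$ when $h\to\infty$ and $m/h\to0$.

\section{Ergodic tool}

We rely on two known results. The first one is due to Furstenberg \cite{F}.

\begin{proposition}\label{furst}
Let $p,q\ge2$ be multiplicatively independent integers. A proper closed subset of $\T$ which is stable under multiplication by $p$ and by $q$ is a finite set of rational points.
\end{proposition}

The second one is part of Theorem 1.3 of Einsiedler and Lindenstrauss \cite{EL}, which generalizes the theorem of Rudolph \cite{R}.

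\begin{proposition}\label{rigid}
Let $\Z^d$, $d\ge2$, act by automorphisms on a solenoid $X$ with no virtually cyclic factor, and let $\mu$ be an ergodic invariant probability measure. There exist a subgroup $\Lambda$ of finite index in $\Z^d$, a decomposition $\mu=(\mu_1+\dots+\mu_J)/J$ into $\Lambda$-invariant ergodic probability measures, and closed $\Lambda$-invariant subgroups $G_j$ of $X$, with the following properties. The measure $\mu_j$ is invariant under translation by $G_j$, and its image on $X/G_j$ has entropy zero for every element of $\Lambda$.
\end{proposition}

We take for $X$ the group of pairs $(u,v)$ of arrays on $\Z^2$, where $u$ is attached to $(p_1,q_1)$ and $v$ to $(p_2,q_2)$, with $\Z^2$ acting by shifts. It is the solenoid dual to $\Z[1/(p_1q_1)]\oplus\Z[1/(p_2q_2)]$, on which $(a,b)$ acts through the multipliers $p_1^aq_1^b$ and $p_2^aq_2^b$. A nonzero element of $\Z^2$ fixes no nontrivial character. So the action on every nontrivial factor is faithful, and no such factor is virtually cyclic.

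Let us say that a closed invariant set $Y\ne\T^2$ is \emph{reduced} if it has the following property: whenever an invariant probability measure on $Y$ has Lebesgue measure as one of its marginals, its other marginal is the Dirac mass at $0$.

\begin{corollary}\label{reduced}
For every closed invariant set $Y\ne\T^2$, there is an integer $M\ge1$ such that $MY$ is reduced.
\end{corollary}

\begin{proof}
Let $\mu$ be an invariant probability measure on $Y$ whose first marginal is Lebesgue measure. We claim that $\mu$ is invariant under horizontal translations. Lift $\mu$ to a shift-invariant measure on $X$. Since Lebesgue measure is ergodic, almost all ergodic components have the same first marginal, and we may assume $\mu$ ergodic. Apply Proposition \ref{rigid}. Under $\mu_j$, the law of each $u(a,b)$ is absolutely continuous and invariant under a power of $p_1$, so it is Lebesgue measure.

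By (\ref{hyp}), there is $(a,b)\in\Lambda\cap\N^2$ for which $g_1=p_1^aq_1^b$ and $g_2=p_2^aq_2^b$ are different. Suppose that the annihilator of $G_j$ contains a character $(r,s)$ with $r\ne0$. Then it contains
$$
(g_1r,g_2s)-g_2(r,s)=\bigl((g_1-g_2)r,\,0\bigr).
$$
This character maps $X/G_j$ onto $\T$, sends $\mu_j$ to Lebesgue measure, and sends the action of $(a,b)$ to multiplication by $g_1\ge2$. This is impossible in entropy zero. Hence $G_j$ contains all pairs $(u,0)$, which proves the claim.

The second marginal of $\mu$ is therefore carried by $\{t\mid \T\times\{t\}\subset Y\}$. By Proposition \ref{furst}, this is a finite set of rational points. Choose $M$ killing both this set and its analogue for vertical circles.

The set $Y$ has Lebesgue measure zero because $A$ is ergodic, so $MY\ne\T^2$. By averaging, any invariant probability measure on $MY$ is the image of one on $Y$. If a marginal of the former is Lebesgue measure, the corresponding marginal of the latter is absolutely continuous and invariant, hence is Lebesgue measure too. The corollary follows.
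\end{proof}

For a reduced set $Y$, let $\widetilde Y$ be the set of $(u,v)\in X$ such that $(u(a,b),v(a,b))\in Y$ at every site. The situation is symmetric in the two arrays and in the two directions of $\Z^2$. \emph{From now on, statements and proofs are written for left sides of triangles of $u$, and are used in all four symmetric forms.} We write $(p,q)$ for the pair attached to $u$ and $(p',q')$ for the other one.

\begin{lemma}\label{strip}
Let $Y$ be reduced and let $\eta>0$. There is an integer $W_0=W_0(Y,\eta)$ with the following property. Let $(u,v)\in\widetilde Y$, let $W\ge W_0$ be an integer, and let $\{a_0\}\times I$ be a segment of the left side of a triangle of $u$, with $|I|\ge P^{3W}$. Then, in the rectangle
$$
\{(a_0-w,b)\mid W<w\le2W,\ b\in I\},
$$
the proportion of sites which are not small for $v$ is at most $\eta$.
\end{lemma}

\begin{proof}
Consider a sequence of such rectangles with $W\to\infty$, and the distributions of the points $(u(a,b),v(a,b))$ over them. Any weak limit is an invariant probability measure on $Y$. In each column, the cycle of Lemma \ref{cycle} has length at most $P^{2W}=o(|I|)$ and is invariant under a subgroup whose order tends to infinity. So the first marginal of the limit is Lebesgue measure, and the second one is the Dirac mass at $0$.
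\end{proof}

\section{Proof of Theorem \ref{main}}

By Corollary \ref{reduced}, we may assume that $Y$ is reduced. As in \cite{F} and \cite{LW}, we examine an orbit at the places where it leaves the neighbourhood of an invariant subgroup. We shall prove that, along a long side of a triangle of one array, the other array is small everywhere except near the two ends. This will force each large triangle to lead to another one, closer to the origin.

If $\{a_0\}\times I$ is a finite segment of the left side of a triangle of $u$, we call $\{a_0-1\}\times I$ a \emph{border}, of length $|I|$. A site of the border is \emph{covered} if it is small for $v$, and is a \emph{defect} otherwise. A \emph{run} is a maximal segment of covered sites. By Lemma \ref{triangles}, a run lies in a single triangle of $v$. If $(a_1,b_1)$ is the corner of that triangle, the \emph{depth} of the run is $a_0-a_1\in[1,\infty]$. Any segment of a border is again a border.

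Consider all borders, of the four symmetric kinds, of all elements of $\widetilde Y$. Let $d(n)$ be the largest number of defects on a border of length at most $n$. Let $\varphi(n)$ be the infimum, over borders of length at least $n$, of the length of the longest run. Both functions are nondecreasing, and
\begin{equation}\label{phid}
\varphi(n)\ge\frac{n-d(n)}{d(n)+1}\,.
\end{equation}
We put $\kappa_2=(\log2)/(2\log P)$. The meaning of ``large'' below may depend on $Y$.

\medskip\noindent{\bf First step.} \emph{We have $d(n)=o(n)$, and $\varphi(n)\ge n^{\kappa_3}$ for large $n$.}

The count which follows is in the spirit of Peierls's contour argument. Fix $\eta>0$ such that $N(h,\eta h)\le2^{h/2}$ for all large $h$, and let $W_0=W_0(Y,\eta)$. Take a border $\{a_0-1\}\times I$ of large length $n$. Put
$$
W=\Bigl\lfloor\frac{\log n}{3\log P}\Bigr\rfloor,\qquad T=\lfloor n^{2\kappa_3}\rfloor,
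$$
where $\kappa_3<1/2$ is so small that $T\,2^{-\kappa_2W/2}\to0$. Let $\mathcal R$ be the rectangle of Lemma \ref{strip}, deprived of its $T+2W_0=o(n)$ lowest rows. For a site $(a,b)\in\mathcal R$ which is small for $v$, let $(a_1,b_1)$ be the corner of its triangle, and put $\ell(a,b)=b-b_1\in[0,\infty]$.

Fix a large integer $L$. If $\ell(a,b)$ is undefined or is less than $L$, one of the sites $(a,b),\dots,(a,b-L)$ is not small for $v$. By Lemma \ref{strip}, this happens for a proportion $o(1)$ of the sites of $\mathcal R$.

Next suppose that $\ell(a,b)=\ell$ with $L\le\ell\le T$, and put $h=\lfloor\kappa_2\min\{\ell,W\}\rfloor$. Since $p'^{\,h}\le q'^{\,\ell}$, the sites $(a+j,b-\ell)$, $0\le j<h$, lie on the bottom side of a triangle of $v$. As $L$ and $n$ are large, we have $h\ge P^{3W_0}$. Apply Lemma \ref{strip} to this segment, with $W_0$ in place of $W$. It gives an integer $w'\in(W_0,2W_0]$ such that at most $\eta h$ of the sites $(a+j,b-\ell-w')$ are not small for $u$. In other words,
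\begin{equation}\label{rare}
u(a,\,b-\ell-w')\in E_p(h,\eta h),\qquad\text{with } b-\ell-w'\in I .
\end{equation}
Use Lemma \ref{cycle} with $w=a_0-a$, noting that $p^h\le2^{W/2}$. An interval of length $3p^{-h}$ contains at most a proportion $3p^{-h}+\kappa_12^{-W}\le4p^{-h}$ of the cycle, and the cycle is shorter than $I$. By Lemma \ref{digits}, there are thus at most
$$
8n\,p^{-h}N(h,\eta h)\le 8n\,2^{-h/2}
$$
rows $b'\in I$ with $u(a,b')\in E_p(h,\eta h)$. By (\ref{rare}), each column of $\mathcal R$ contains at most $8W_0\,n\,2^{-h/2}$ sites with $\ell(a,b)=\ell$. Summing over $L\le\ell\le T$, we get a proportion
$$
O\bigl(2^{-\kappa_2L/2}+T\,2^{-\kappa_2W/2}\bigr),
$$
with an implied constant independent of $L$ and $n$.

Let $n$, and then $L$, tend to infinity. We find a column of $\mathcal R$ in which all but $o(n)$ sites satisfy $\ell(a,b)>T$, uniformly in the border. Since $P^{2W}\le2^{T/2}$, the triangle of such a site contains $(a_0-1,b')$ for $b-T\le b'\le b-T/2$. So the site $(a_0-1,b-T)$ is covered, and it lies in a run of length at least $T/2\ge n^{\kappa_3}$. This gives both assertions.

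\medskip\noindent{\bf Second step.} \emph{A run of large length $L$ has depth at least $\kappa_2\varphi(L)$.}

Let $\{a_0-1\}\times J$ be the run, lying along a triangle $\Delta$ of $u$. Let $(a_1,b_1)$ be the corner of the triangle of $v$ which contains it. We may assume that $a_1$ is finite. Then $\{a_1\}\times J$ is on the left side of that triangle, so $\{a_1-1\}\times J$ is a border of length $L$. It contains $f=\varphi(L)$ consecutive sites
$$
(a_1-1,b),\ \dots,\ (a_1-1,b+f-1)
$$
which are small for $u$. They lie in one triangle $\Delta'$ of $u$, and $\Delta'\ne\Delta$ because $a_1-1<a_0$. The site $(a_0,b)$ is in the quadrant of $\Delta'$. It is not in $\Delta'$, since it is in $\Delta$. Hence $p^{\,a_0-a_1+1}>q^{f-1}$, which yields $a_0-a_1>2\kappa_2(f-1)-1\ge\kappa_2f$.

\medskip\noindent{\bf Third step.} \emph{For large $n$, we have}
\begin{equation}\label{few}
d(n)\le\exp\bigl((\log n)^{1/3}\bigr).
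\end{equation}

Take a border $\{a_0-1\}\times I$ with $|I|\le n$, and put
$$
h=\lceil\log_2(\kappa_1n)\rceil,\qquad L=(h/\kappa_2)^{1/\kappa_3}.
$$
Call a run \emph{long} if its length is at least $L$. By the first two steps, a long run has depth at least $h$.

Let $b$ be the lowest row of a long run, and suppose that $b-1\in I$. Then $(a_0-1,b-1)$ is a defect, so $b$ is the bottom row of the triangle containing the run. The sites $(a,b)$ with $a_0-h\le a<a_0$ lie on the bottom side of this triangle. The sites just below them form a border of length $h$, which has at most $d(h)$ defects. This means that
$$
u(a_0-h,\,b-1)\in E_p(h,d(h)).
$$
By Lemmas \ref{cycle} and \ref{digits}, this leaves at most $3N(h,d(h))$ possibilities for $\rho_h(b-1)\in p^{-h}\Z/\Z$. The cycle of Lemma \ref{cycle} has at least $2^h/\kappa_1\ge n$ elements, so $\rho_h$ is injective on $I$. The border therefore has at most $1+3N(h,d(h))$ long runs.

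The segments which remain after removing the long runs are borders with no run of length $\ge L$. By the first step, each has length at most $L^{1/\kappa_3}$. Consequently
\begin{equation}\label{boot}
d(n)\le(\log n)^{\kappa_4}\,N(h,d(h)),\qquad h=O(\log n).
\end{equation}
We use this inequality twice. From $d(h)=o(h)$ we get $N(h,d(h))=e^{o(h)}$, hence $d(n)\le n^{o(1)}$. From $d(h)\le h^{o(1)}$ we then get $N(h,d(h))\le\exp(h^{o(1)})$, and (\ref{few}) follows.

\medskip\noindent{\bf Fourth step.} \emph{If $D$ is a large integer, the central site of every border of length $2D+1$ is covered.}

Let $\{a_0-1\}\times I$ be such a border, and put $K=\lceil\exp\sqrt{\log D}\,\rceil$. We first show that defects are never isolated. Let $R\ge1$ be an integer with $KR\le D$, and let $(a_0-1,b)$ be a defect such that all rows within distance $KR/3$ of $b$ are in $I$. We claim that there is another defect at a distance between $R$ and $KR/3$ from it.

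If not, the sites $(a_0-1,b-R)$ and $(a_0-1,b+R)$ lie in runs of length at least $KR/4$. Let $\Delta_-$ and $\Delta_+$ be their triangles, and put $h=\lceil R/\kappa_2\rceil$. By the second step, (\ref{phid}) and (\ref{few}), both runs have depth at least
$$
\frac{\kappa_2KR}{16\exp\bigl((\log D)^{1/3}\bigr)}\ \ge\ h+1 .
$$
The site $(a_0-1-h,\,b+R)$ is thus in both quadrants. It lies in $\Delta_+$, and it also lies in $\Delta_-$ because $p'^{\,h}\ge q'^{\,2R}$. So $\Delta_-=\Delta_+$. This triangle then contains the defect $(a_0-1,b)$, which is absurd. The claim is proved.

Suppose now that the central site is a defect, and let $m$ be the largest integer with $K^m\le D$. Apply the claim successively with $R=K^{m-1},K^{m-2},\dots,1$, each time to all the defects obtained so far. After $j$ stages we have $2^j$ defects, at mutual distances at least $K^{m-j}$. All the rows involved are within $(K^m+K^{m-1}+\cdots)/3\le D$ of the centre, so the claim applies at each stage. Hence $d(2D+1)\ge2^m$. Since $m\sim\sqrt{\log D}$, this contradicts (\ref{few}).

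\medskip\noindent{\bf Fifth step.} \emph{Return to $\T^2$.}

Fix $D$ as in the fourth step, and put $H=D+1$. A point $(x,y)\in\T^2$ defines two arrays on $\N^2$, namely $p_1^aq_1^bx$ and $p_2^aq_2^by$. There is an integer $C$ such that, for the arrays defined by any point of $A^CB^CY$, the central site of every border of length $2H+1$ is covered.

Indeed, suppose that there are counterexamples with $C\to\infty$. Each of them extends to the sites $a,b\ge-C$, with values in $Y$. Move the offending site to the origin and pass to a limit. By (\ref{outside}), we obtain, up to symmetry, a pair $(u,v)\in\widetilde Y$ such that $u$ is small on $\{1\}\times[-H,H]$, with $\|u(0,0)\|\ge1/(2P)$ and $\|v(0,0)\|\ge\eps$. Then $\{0\}\times[-H,H]$ is a border. By the fourth step, $(0,0)$ and $(0,1)$ are both small for $v$. This gives $\|v(0,0)\|\le\eps/2$, a contradiction.

Consider now the two arrays on $\N^2$ defined by a point $(x_1,x_2)\in A^CB^CY$. For a triangle $\Delta=\Delta_\delta$ with corner $(a_0,b_0)$, define its \emph{size} and its \emph{reach}, both possibly infinite, by
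$$
s(\Delta)=\log\frac{\eps}{|\delta|p^{a_0}q^{b_0}},\qquad r(\Delta)=\sup\{a+b\mid(a,b)\in\Delta\}.
$$
Suppose that $a_0\ge1$ and that $s(\Delta)$ is large. By the choice of $C$, the other array has a triangle $\Delta'$ with the following property:
\begin{equation}\label{succ}
(a_0,b)\in\Delta,\quad b\ge b_0+2H\quad\Longrightarrow\quad\{a_0-1\}\times[b_0+H,\,b-H]\subset\Delta'.
\end{equation}
We call $\Delta'$ the \emph{left successor} of $\Delta$. Its corner satisfies $a_0'<a_0$ and $b_0'\le b_0+H$. Taking $b$ as large as possible in (\ref{succ}), we get
\begin{equation}\label{sizes}
s(\Delta')\ge\kappa_2\,s(\Delta)-O(H),\qquad r(\Delta')\ge\kappa_2\,r(\Delta)-O(H).
\end{equation}
When $b_0\ge1$, the \emph{lower successor} is defined symmetrically.

Starting from a triangle of large size, one cannot take left successors three times in a row. Otherwise, since the two arrays alternate, we find three consecutive triangles $\Delta,\Delta',\Delta''$ of large size such that the slope $\theta=\log p/\log q$ attached to $\Delta$ and $\Delta''$ is at most the slope attached to $\Delta'$. Put $b=b_0+4H+\lceil2\theta\rceil+1$, so that $(a_0,b)\in\Delta$. By (\ref{succ}), $\Delta'$ contains $(a_0-1,b-H)$. By the inequality between the slopes, it contains
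$$
(a_0',b'),\qquad\text{where } b'=b-H+\lfloor\theta(a_0-1-a_0')\rfloor\ge b_0'+2H .
$$
By (\ref{succ}) again, $\Delta''$ contains $(a_0'-1,b'-H)$, and $b_0''\le b_0+2H$. Now
$$
(b'-H)+\theta(a_0'-1)\ \ge\ (b_0+2H)+\theta a_0 .
$$
Hence $\Delta''$ contains the site $(a_0,b_0+2H)$ of $\Delta$. So $\Delta''=\Delta$, which contradicts $a_0''<a_0$. The same argument applies to lower successors.

From a triangle of large size, at most two left steps thus lead to a triangle with $a_0=0$. At most two lower steps then lead to a triangle $\Delta^*$ whose corner is $(a^*,0)$ with $a^*\le2H$. If $\Delta^*$ belongs to the array of $x_i$, we have
$$
\|p_i^{2H}x_i\|\le P^{2H}\,2^{-r(\Delta^*)} .
$$
By (\ref{sizes}), $r(\Delta^*)$ tends to infinity with the reach of the initial triangle. A site $(a,b)$ with $\|p_1^aq_1^bx_1\|\le\eps_1\le\eps$ lies in a triangle of size at least $\log(\eps/\eps_1)$ and of reach at least $a+b$. We have therefore proved the following statement, with $M_1=(p_1q_1p_2q_2)^{C+2H}$.

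\begin{quote}
$(*)$ For each reduced set $Y$, there are $\eps_1>0$ and $M_1\ge1$ such that, if $(x,y)\in Y$ and if $\|p_1^aq_1^bx\|\le\eps_1$ for pairs $(a,b)$ with $\min\{a,b\}$ arbitrarily large, then $M_1x=0$ or $M_1y=0$.
\end{quote}

It remains to deal with the points $(x,y)\in Y$ to which $(*)$ does not apply. For such a point, there is $n$ such that $(p_1q_1)^nx$ belongs to
$$
F=\{t\in\T\mid\|p_1^aq_1^bt\|\ge\eps_1\ \text{for all } a,b\in\N\}.
$$
By Proposition \ref{furst}, some integer $M_2\ge1$ kills $F$. By Corollary \ref{reduced}, there is a multiple $M_3$ of $M_2$ such that $M_3Y$ is reduced. We have $p_1^aq_1^bM_3x=0$ for all $a,b\ge n$. So $(*)$ applies to the point $(M_3x,M_3y)$ of $M_3Y$, with an integer $M_1'$ depending only on $M_3Y$. The integer $M=M_1M_1'M_3$ has the property required in Theorem \ref{main}. \qed

\end{document}
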